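\documentclass{amsart}
\usepackage{amssymb}

\def\sD{{\mathfrak D}}
\def\sH{{\mathfrak H}}
\def\sK{{\mathfrak K}}
\def\fb{{\mathfrak b}}
\def\dR{{\mathbb R}}
\def\dZ{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\RE}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The subspace perturbation problem]
{Completion of block operators and the subspace perturbation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
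Let $A$ be a selfadjoint operator whose spectrum consists of two
parts at distance $d>0$, and let $V$ be selfadjoint with
$\|V\|<d/2$. The subspace perturbation problem of V.~Kostrykin,
K.A.~Makarov, and A.K.~Motovilov asks whether the maximal angle
between the corresponding spectral subspaces of $A$ and $A+V$ is
always less than $\pi/2$. This was known for $\|V\|<0.4548\,d$. Here
the question is answered in the affirmative and the optimal estimate
is found: the angle is at most $\pi\|V\|/(2d)$, and equality can
occur for every value of $\|V\|<d/2$.

The solution rests on completions of a block operator which create no
new negative directions. They lead to the bound $\pi/4$ for all
operators in an operator interval, without any assumption on the
lengths or the arrangement of the spectral gaps. The optimal estimate
then follows from a nonlinear version of H.~Bohr's inequality, which
also sharpens the $\sin\theta$ theorem of Bhatia, Davis, and
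McIntosh. Finally, the estimate is extended to nonselfadjoint
perturbations, and this gives the exact stability threshold for a
class of selfadjoint operators in Kre\u{\i}n spaces.
\end{abstract}

\maketitle

\section{Introduction}

More than fifty years ago C.~Davis and W.M.~Kahan \cite{DK}
determined how far a spectral subspace of a selfadjoint operator can
be rotated by a perturbation, provided that the relevant part of the
spectrum can be isolated by a single interval. To describe their
result let $A$ be a possibly unbounded selfadjoint operator in a
Hilbert space $\sH$, with spectral measure $E_A$, and assume that
\begin{equation}\label{gap}
 \spec A=\sigma\cup\Sigma,\qquad d:=\dist(\sigma,\Sigma)>0,
\end{equation}
where $\sigma$ and $\Sigma$ are nonempty. If $V=V^*$ and $\|V\|<d/2$,
then the spectrum of $A+V$ again splits into two parts, one of which
lies in the open $d/2$-neighborhood $O_{d/2}(\sigma)$ of $\sigma$. Put
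\begin{equation}\label{PQ}
 P=E_A(\sigma),\qquad Q=E_{A+V}(O_{d/2}(\sigma)),\qquad
 \theta=\arcsin\|P-Q\|.
\end{equation}
The number $\theta$ is the maximal angle between $\ran P$ and $\ran
Q$. If the convex hull of one of the sets $\sigma$, $\Sigma$ does not
meet the other, then the $\sin2\theta$ theorem in \cite{DK} yields
\[
 \theta\le\tfrac12\arcsin\bigl(2\|V\|/d\bigr)<\pi/4 .
\]

Spectral sets in an arbitrary position were treated later by
R.~Bhatia, C.~Davis, and A.~McIntosh \cite{BDM}. For selfadjoint $A$
and $B$ and Borel sets $\sigma$ and $\Sigma$ at distance $\delta>0$
their Fourier method gives
\begin{equation}\label{BDM}
 \|E_A(\sigma)E_B(\Sigma)\|\le\frac{\pi}{2}\,\frac{\|A-B\|}{\delta},
\end{equation}
and R.~McEachin \cite{Mc} showed that the constant $\pi/2$ cannot be
lowered. Because of this constant, \eqref{BDM} gives no information
on $\theta$ when $\|V\|$ is close to $d/2$. In 2003 V.~Kostrykin,
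K.A.~Makarov, and A.K.~Motovilov \cite{KMM03} asked whether
\begin{equation}\label{problem}
 \|V\|<d/2\quad\Rightarrow\quad\|P-Q\|<1
\end{equation}
holds under the sole assumption \eqref{gap}. This question is known
as the subspace perturbation problem. They proved that $\|P-Q\|<1$ if
$\|V\|<cd$ with $c=2/(2+\pi)=0.3889\ldots$. The constant was raised to
$0.4323\ldots$ by K.A.~Makarov and A.~Seelmann \cite{MS}, to
$0.4541\ldots$ by S.~Albeverio and A.K.~Motovilov \cite{AM}, and to
\[
 c=\frac12-\frac12\Bigl(1-\frac{\sqrt3}{\pi}\Bigr)^3=0.4548\ldots
\]
by A.~Seelmann \cite{S18}; see also \cite{S14,S19}. To our knowledge
the last value is the best one in the literature. These improvements
are obtained by adding up local estimates along the path $A+tV$,
$0\le t\le1$. The local estimates deteriorate as the gaps shrink, and
therefore the method stops short of $c=1/2$.

In this paper the implication \eqref{problem} is proved. In fact, we
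show that
\begin{equation}\label{main}
 \theta\le\frac{\pi}{2}\,\frac{\|V\|}{d}<\frac{\pi}{4}
 \qquad\text{whenever }\ \|V\|<d/2,
\end{equation}
and that the first inequality is optimal for every value of
$\|V\|/d$.

The idea which leads to \eqref{problem} is taken from the work of
D.~Baidiuk and S.~Hassi \cite{BH} on extension theory. Generalizing a
theorem of Yu.L.~Shmul'yan \cite{Sh}, they showed that the completions
of a block operator which preserve the negative index of its given
corner are precisely those lying above one minimal completion. They
also used the fact that inversion reverses the order of two
indefinite operators with the same inertia, in order to carry
operator intervals through a Cayley transform. In the present problem
the inertia of $A+V-t$ does not depend on $V$ when $t$ is a boundary
point of $O_{d/2}(\sigma)$. Hence the interval $A-\|V\|\le A+V\le
A+\|V\|$ can be carried through a rational function with poles at any
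finite number of such points. If this function is positive near
$\sigma$ and negative near $\Sigma$, then all gaps are merged into a
single one.

In Section~\ref{sec2} the required form of the completion theorem is
stated and proved. In Section~\ref{sec3} it is applied to operator
intervals; the result is Theorem~\ref{interval}, which admits
unbounded perturbations and contains the solution of \eqref{problem},
see Corollary~\ref{solution}. Section~\ref{sec4} is devoted to the
optimal estimate. The additional tool there is L.~H\"ormander's method
of counting zeros \cite{Ho}. It shows that, for $\|A-B\|\le\delta$, the
right side of \eqref{BDM} can be replaced by its sine, see
Theorem~\ref{sine}, and this leads to \eqref{main} in
Theorem~\ref{optimal}. In Section~\ref{sec5} the estimate is extended
to nonselfadjoint perturbations and applied to operators in Kre\u{\i}n
spaces.

\section{A completion problem with a quasi-definite corner}
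\label{sec2}

The set of bounded operators from $\sK$ to $\sH$ is denoted by
$[\sK,\sH]$, and $[\sH]=[\sH,\sH]$. Let
\begin{equation}\label{decomp}
 \sH=\sH_+\oplus\sH_-,\qquad J=I_{\sH_+}\oplus(-I_{\sH_-}).
\end{equation}
An operator $H=H^*\in[\sH]$ is called \emph{quasi-definite} with
respect to \eqref{decomp} if $\pm(Hf,f)\ge\e\|f\|^2$ for some $\e>0$
and all $f\in\sH_\pm$. Equivalently, $\RE(JH)\ge\e I$; in particular,
$H$ has a bounded inverse. The subspaces $\sH_\pm$ need not be
invariant under $H$, and both may be infinite-dimensional.

\subsection{Completions preserving a maximal negative subspace}

A subspace is negative for a selfadjoint operator if the associated
quadratic form is negative on all its nonzero vectors. The next
statement is a version of \cite[Theorem~2.2]{BH} in which the corner
is invertible and the negative subspace is prescribed.

\begin{lemma}\label{completion}
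Let $H$ be quasi-definite with respect to \eqref{decomp}, let
$C\in[\sK,\sH]$, and let $Y=Y^*\in[\sK]$. Then $\sH_-$ is a maximal
negative subspace of $\sH\oplus\sK$ for
\[
 \mathbf H=\begin{pmatrix}H&C\\C^*&Y\end{pmatrix}
\]
if and only if $Y\ge C^*H^{-1}C$.
\end{lemma}

\begin{proof}
The negative subspace $\sH_-$ is maximal precisely when
\begin{equation}\label{coset}
 \text{every coset of $\sH_-$ in $\sH\oplus\sK$ contains a vector
 $\xi$ with $(\mathbf H\xi,\xi)\ge0$.}
\end{equation}
For $\xi=f\oplus k$ and $g=f+H^{-1}Ck$ one has
\[
 (\mathbf H\xi,\xi)=(Hg,g)+((Y-C^*H^{-1}C)k,k).
\]
Every coset contains a vector for which $g\in\sH_+$. Hence $Y\ge
C^*H^{-1}C$ implies \eqref{coset}. Conversely, assume that the last
term is negative for some $k$. On the coset of $(-H^{-1}Ck)\oplus k$
one has $g\in\sH_-$, and thus \eqref{coset} fails.
\end{proof}

The solution set in Lemma~\ref{completion} grows together with the
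corner $H$. This gives the following antitonicity property, which is
known in various forms; cf. \cite{BHSW} and \cite[Section~6.1]{BH}.

\begin{corollary}\label{anti}
If $H_1\le H_2$ are quasi-definite with respect to the same
decomposition, then $H_2^{-1}\le H_1^{-1}$.
\end{corollary}

\begin{proof}
Take $C=I$ and $Y=H_1^{-1}$. Then \eqref{coset} holds with $H=H_1$,
and therefore also with $H=H_2$. By Lemma~\ref{completion}, $Y\ge
H_2^{-1}$.
\end{proof}

\subsection{The angle in the case of one gap}

The next lemma is a limiting case of the $\tan2\theta$ theorem in
\cite{DK}. A short proof is included.

\begin{lemma}\label{onegap}
Let $T=T^*\in[\sH]$ with $\ker T=\{0\}$, and let $P$ be an orthogonal
projection such that $PTP\ge0$ and $(I-P)T(I-P)\le0$. Then
$Q=E_T((0,\infty))$ satisfies $\|P-Q\|\le1/\sqrt2$.
\end{lemma}

\begin{proof}
Put $J=2P-I$ and $T_\e=T+\e J$, $\e>0$. Then $\RE(JT_\e)\ge\e I$, and
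$JT_\e=U|T_\e|$ with the unitary operator $U=J\sign T_\e$. If
$\zeta\in\spec U$, then there are unit vectors $f_n$ with
$(U^*-\bar\zeta)f_n\to0$, and
\[
 \e\le\RE(|T_\e|f_n,U^*f_n)=(\RE\zeta)(|T_\e|f_n,f_n)+o(1).
\]
Thus $\RE\zeta>0$, so that $\RE(J\sign T_\e)\ge0$. Since $\ker
T=\{0\}$, the operators $\sign T_\e$ converge strongly to $\sign
T=2Q-I$ as $\e\searrow0$. Consequently,
\[
 4(P-Q)^2=(J-\sign T)^2=2I-2\RE(J\sign T)\le2I. \qedhere
\]
\end{proof}

\section{Spectral subspaces in an operator interval}
\label{sec3}

In this section $A$ is an arbitrary selfadjoint operator in $\sH$.
Put $\Lambda=(I+|A|)^{1/2}$ and $\sD=\dom\Lambda$. Let $l\le u$ be
real Borel functions on $\spec A$, both bounded in modulus by a
multiple of $1+|a|$. We consider symmetric sesquilinear forms $\fb$
on $\sD$ which lie between $l(A)$ and $u(A)$:
\begin{equation}\label{between}
 \int l(a)\,d(E_A(a)f,f)\le\fb[f,f]\le\int u(a)\,d(E_A(a)f,f),
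 \qquad f\in\sD.
\end{equation}

\begin{definition}
A point $t\in\dR$ is called \emph{free} if there is $\e>0$ such that
\[
 \dist\bigl(t,[l(a),u(a)]\bigr)\ge\e(1+|a|)
 \quad\text{for all }a\in\spec A.
\]
\end{definition}

The first assertion of the next lemma is a standard representation
result, cf. \cite{GKMV}. The second one is an application of
Corollary~\ref{anti}.

\begin{lemma}\label{resolvent}
Let $\fb$ satisfy \eqref{between} and assume that a free point
exists. Then there is a unique selfadjoint operator $B$ such that
$\dom B\subset\sD$ and $(Bf,g)=\fb[f,g]$ for $f\in\dom B$, $g\in\sD$.
Every free point $t$ belongs to the resolvent set of $B$, and
\begin{equation}\label{resineq}
 (t-l(A))^{-1}\le(t-B)^{-1}\le(t-u(A))^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t$ be free and define $H=H^*\in[\sH]$ by
\[
 (Hf,g)=\fb[\Lambda^{-1}f,\Lambda^{-1}g]
        -t(\Lambda^{-1}f,\Lambda^{-1}g).
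\]
Then \eqref{between} means that $H_1\le H\le H_2$, where
\[
 H_1=(l(A)-t)\Lambda^{-2},\qquad H_2=(u(A)-t)\Lambda^{-2}.
\]
Since $t$ is free, $\sH$ is the orthogonal sum of
\[
 \sH_+=\ran E_A(\{a:\,l(a)>t\}),\qquad
 \sH_-=\ran E_A(\{a:\,u(a)<t\}),
\]
and $H_1\ge\e I$ on $\sH_+$, while $H_2\le-\e I$ on $\sH_-$. Hence all
three operators are quasi-definite with respect to this
decomposition.

The operator $\Lambda H\Lambda$ is the inverse of the bounded
injective selfadjoint operator $\Lambda^{-1}H^{-1}\Lambda^{-1}$.
Therefore $B:=t+\Lambda H\Lambda$ is selfadjoint. Its graph consists
of all pairs $\{f,h\}\in\sD\times\sH$ with $\fb[f,g]=(h,g)$ for every
$g\in\sD$. So $B$ does not depend on $t$, and it extends every
operator with the stated properties, which proves uniqueness. By
Corollary~\ref{anti}, $H_2^{-1}\le H^{-1}\le H_1^{-1}$. Multiplication
by $\Lambda^{-1}$ on both sides and a change of sign give
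\eqref{resineq}.
\end{proof}

The inequalities \eqref{resineq} for different free points can be
added, although they come from different decompositions of $\sH$.
This observation is the basis of the next theorem.

\begin{theorem}\label{interval}
Let $B$ be as in Lemma~\ref{resolvent}. Let $Z$ be a set of free
points without finite accumulation points, and let $\Omega$ be the
union of an arbitrary family of components of $\dR\setminus Z$. Then
the projections
\[
 P=E_A(\{a:\,[l(a),u(a)]\subset\Omega\}),\qquad Q=E_B(\Omega)
\]
satisfy $\|P-Q\|\le1/\sqrt2$.
\end{theorem}

\begin{proof}
Each interval $[l(a),u(a)]$ lies in one component of $\dR\setminus
Z$. Hence $P$ and $Q$ are strong limits of the projections which
correspond to finite subfamilies, and we may assume that the family is
finite. The common endpoints of adjacent components can be added to
$\Omega$ without changing $P$ or $Q$. Then $\Omega$ is a finite union
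of open intervals with disjoint closures. Let $Z_0$ and $Z_\infty$ be
the sets of their finite left and right endpoints, respectively. The
passage from $\Omega$ to $\dR\setminus\overline\Omega$ interchanges
these sets and replaces $P,Q$ by $I-P,I-Q$. So we may also assume that
$\#Z_0\le\#Z_\infty$.

Consider the rational function
\[
 m(x)=\pm\prod_{t\in Z_0}(x-t)\Big/\prod_{t\in Z_\infty}(x-t).
\]
It changes sign exactly at the boundary points of $\Omega$. Choose the
sign in front so that $m>0$ on $\Omega$ and $m<0$ on
$\dR\setminus\overline\Omega$. Since $m$ is bounded at infinity and is
positive immediately to the left of each pole, its partial fraction
expansion has the form
\[
 m(x)=c+\sum_{t\in Z_\infty}\frac{c_t}{t-x},\qquad c\in\dR,\quad c_t>0.
\]
By Lemma~\ref{resolvent} the operator $T=m(B)$ is bounded and
\[
 m(l(A))\le T\le m(u(A)).
\]
If $[l(a),u(a)]\subset\Omega$, then $m(l(a))>0$, and otherwise
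$m(u(a))<0$. Therefore $PTP\ge0$ and $(I-P)T(I-P)\le0$. Moreover,
$\ker T=\{0\}$, because the zeros of $m$ are free points, and
$E_T((0,\infty))=E_B(\Omega)=Q$. It remains to apply
Lemma~\ref{onegap}.
\end{proof}

The subspace perturbation problem is the special case where $u-l$ is
constant.

\begin{corollary}\label{solution}
Let $A$ satisfy \eqref{gap} and let $V=V^*\in[\sH]$ with $\|V\|<d/2$.
Then the projections in \eqref{PQ} satisfy $\|P-Q\|\le1/\sqrt2$. In
particular, \eqref{problem} holds.
\end{corollary}

\begin{proof}
The form of $A+V$ on $\sD$ satisfies \eqref{between} with
$l(a)=a-\|V\|$ and $u(a)=a+\|V\|$. Let $\Omega=O_{d/2}(\sigma)$ and
let $Z$ be its boundary. The components of $\Omega$ have length at
least $d$, so that $Z$ has no finite accumulation points. Every $t\in
Z$ satisfies $\dist(t,\spec A)\ge d/2>\|V\|$ and is therefore free. By
the uniqueness in Lemma~\ref{resolvent}, $B=A+V$. Finally,
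$[l(a),u(a)]\subset\Omega$ if and only if $a\in\sigma$.
\end{proof}

Theorem~\ref{interval} requires no relation between the lengths of
different intervals $[l(a),u(a)]$. For instance, let $A$ have discrete
spectrum $\{a_n\}$, let $l(a_n)=a_n-w_n$ and $u(a_n)=a_n+w_n$, and
assume that $\limsup w_n/|a_n|<1$. If the intervals
$[a_n-w_n,a_n+w_n]$ are pairwise disjoint, then the spectral subspace
of $A$ belonging to any set of eigenvalues is rotated by at most
$\pi/4$.

\section{The optimal estimate for the angle}
\label{sec4}

\subsection{A nonlinear version of H.~Bohr's inequality}

A bounded continuous function $h$ on $\dR$ is said to have the
\emph{spectral gap} $(-\delta,\delta)$ if $\int h\varphi\,ds=0$ for
every $\varphi\in L^1(\dR)$ whose Fourier transform
$\int\varphi(s)e^{ist}ds$ has compact support in $(-\delta,\delta)$.
For such functions the classical inequality of H.~Bohr states that
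$|h'|\le w$ implies $|h|\le\pi w/(2\delta)$. The next lemma shows that
the same implication holds for $\arcsin h$, although $\arcsin h$ need
not have a spectral gap. The proof follows H\"ormander's treatment of
Bohr's inequality \cite{Ho}, by periodization and comparison with the
extremal function.

\begin{lemma}\label{Bohr}
Let $0<w<\delta$ and let $h\in C^1(\dR)$ be a real function with the
spectral gap $(-\delta,\delta)$ such that
\begin{equation}\label{disk}
 (h')^2+w^2h^2\le w^2 .
\end{equation}
Then $h(0)\le\sin\bigl(\pi w/(2\delta)\bigr)$.
\end{lemma}

\begin{proof}
Fix $w_1\in(w,\delta)$. For an integer $N$ put
\[
 L=2\pi(N+1)/\delta,\qquad \omega=2\pi N/L=\delta N/(N+1),
\]
and let $N$ be so large that $w_1<\omega$. The function
$k(s)=(\sin\pi s/(\pi s))^2$ has its Fourier transform supported in
$[-2\pi,2\pi]$. It vanishes at the nonzero integers, and
$\sum_{n\in\dZ}k(s+n)=1$, $\sum_{n\in\dZ}|k'(s+n)|\le C$ with an
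absolute constant $C>0$. The $L$-periodic function
\[
 h_L(s)=\sum_{n\in\dZ}h(s+nL)\,k(n+s/L)
\]
therefore satisfies $h_L(0)=h(0)$ and $|h_L|\le1$. For $|n|\le N-1$
the spectral gap gives
\[
 \int_0^Lh_L(s)e^{-2\pi ins/L}\,ds
 =\int_\dR h(s)k(s/L)e^{-2\pi ins/L}\,ds=0 .
\]
Up to an error of length at most $C/L$, the vector $(h_L',wh_L)$ is a
convex combination of values of $(h',wh)$. By \eqref{disk} its length
is at most $w+C/L$. Hence
\[
 g=\frac{w}{w+C/L}\,h_L
\]
satisfies \eqref{disk} and $|g|<1$. Thus $\vartheta=\arcsin g$ is a
$C^1$-function with $|\vartheta'|\le w$.

Define a function $\vartheta_0$ of period $2\pi/\omega=L/N$ by
\[
 \vartheta_0(s)=w_1\Bigl(\frac{\pi}{2\omega}-|s|\Bigr),\qquad
 |s|\le\pi/\omega,
\]
and put $g_0=\sin\vartheta_0$. Then $|\vartheta_0|<\pi/2$ and
$g_0(s+\pi/\omega)=-g_0(s)$. The frequencies of $g_0$ are odd
multiples of $\omega$. Consequently, $g-g_0$ is orthogonal to all
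$L$-periodic trigonometric polynomials of degree at most $N-1$.

Assume that $g(0)>g_0(0)$. The functions $g-g_0$ and
$\vartheta-\vartheta_0$ have the same zeros. Since $w<w_1$, the latter
function is strictly monotone on each of the $2N$ intervals
$[j\pi/\omega,(j+1)\pi/\omega]$ which make up one period. It decreases
on $[-\pi/\omega,0]$ and increases on $[0,\pi/\omega]$, so that it has
no zeros in these two intervals. Hence $g-g_0$ has at most $2N-2$
zeros in a period. Let $s_1,\dots,s_{2r}$, $r\le N-1$, be those at
which it changes sign. Then
\[
 p(s)=\prod_{j=1}^{2r}\sin\frac{\pi(s-s_j)}{L}
\]
is an $L$-periodic trigonometric polynomial of degree $r$, and
$(g-g_0)p$ is of one sign and does not vanish identically. This
contradicts the orthogonality.

Thus $g(0)\le\sin(\pi w_1/(2\omega))$. Now let $N\to\infty$ and then
$w_1\searrow w$.
\end{proof}

\subsection{Products of spectral projections}

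Lemma~\ref{Bohr} leads to the following improvement of \eqref{BDM}.

\begin{theorem}\label{sine}
Let $A$ be selfadjoint, let $V=V^*\in[\sH]$, and put $B=A+V$. If
$\sigma$ and $\Sigma$ are Borel sets with
$\dist(\sigma,\Sigma)\ge\delta>\|V\|$, then
\[
 \|E_A(\sigma)E_B(\Sigma)\|\le\sin\frac{\pi\|V\|}{2\delta}.
\]
\end{theorem}

\begin{proof}
We may assume that $w:=\|V\|>0$. Let $f\in\ran E_B(\Sigma)$ and
$g\in\ran E_A(\sigma)$ be unit vectors, and put
\[
 y(s)=e^{-isA}e^{isB}f,\qquad h(s)=\RE(y(s),g).
\]
The function $y$ is continuously differentiable with
$y'(s)=ie^{-isA}Ve^{isB}f$. Thus $\|y\|=1$, $\|y'\|\le w$, and
$\RE(y',y)=0$. Bessel's inequality for the real inner product
$\RE(\cdot,\cdot)$ shows that $h$ satisfies \eqref{disk}.

Next let $\varphi\in L^1(\dR)$ have its Fourier transform supported in
$(-\delta,\delta)$. We claim that
\begin{equation}\label{vanish}
 \int_\dR\varphi(s)\,e^{-isA}E_A(\sigma)E_B(\Sigma)e^{isB}\,ds=0 .
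\end{equation}
Choose Borel functions $p:\sigma\to\sigma$ and $q:\Sigma\to\Sigma$ with
countably many values, each differing from the identity by at most
$\e$. Replace the parts of $A$ and $B$ in $\ran E_A(\sigma)$ and $\ran
E_B(\Sigma)$ by $p(A)$ and $q(B)$. These operators have orthonormal
bases of eigenvectors. In these bases every matrix element of the
integral contains a factor $\int\varphi(s)e^{is(b-a)}ds$ with
$a\in\sigma$, $b\in\Sigma$, and hence it vanishes. Letting
$\e\searrow0$, one obtains \eqref{vanish} by dominated convergence.

By \eqref{vanish}, applied to $\varphi$ and $\bar\varphi$, the function
$h$ has the spectral gap $(-\delta,\delta)$. Hence
$\RE(f,g)=h(0)\le\sin(\pi w/(2\delta))$ by Lemma~\ref{Bohr}. The
supremum over $f$ and $g$ gives the assertion.
\end{proof}

The reflection used in the next proof goes back to the proof of the
$\sin2\theta$ theorem in \cite{DK}. In \cite{S14} it was applied to
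general spectral sets, with $\pi v/d$ in place of $\sin(\pi v/d)$ on
the right side of \eqref{double}.

\begin{corollary}\label{commutator}
Let $A$ satisfy \eqref{gap} and let $P=E_A(\sigma)$. Let $Q$ be an
orthogonal projection such that $Q(\dom A)\subset\dom A$ and
$\|AQ-QA\|\le v<d/2$. Then $\theta=\arcsin\|P-Q\|$ satisfies
\begin{equation}\label{double}
 \sin2\theta\le\sin(\pi v/d).
\end{equation}
\end{corollary}

\begin{proof}
Put $R=2Q-I$ and $B=RAR$. Then $\dom B=\dom A$, $\|B-A\|\le2v<d$, and
$E_B(\Sigma)=R(I-P)R$. With $K=PQ(I-P)$, Theorem~\ref{sine} gives
\[
 2\|K\|=\|PR(I-P)R\|\le\sin(\pi v/d).
\]
The operator $D=(P-Q)^2$ equals $P(I-Q)P+(I-P)Q(I-P)$, and therefore
\[
 D(I-D)=KK^*+K^*K .
\]
The two summands act in orthogonal subspaces, so that
$\|D(I-D)\|=\|K\|^2$. Since $\sin^2\theta=\|D\|\in\spec D$, it follows
that $\sin\theta\cos\theta\le\|K\|$.
\end{proof}

\subsection{The main result}

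The inequality \eqref{double} does not distinguish between $\theta$
and $\pi/2-\theta$. This ambiguity is removed by
Corollary~\ref{solution}.

\begin{theorem}\label{optimal}
Let $A$ satisfy \eqref{gap}, let $V=V^*\in[\sH]$ with $\|V\|<d/2$, and
let $P$ and $Q$ be given by \eqref{PQ}. Then:
\begin{enumerate}\def\labelenumi{\rm(\roman{enumi})}
\item The projections satisfy
\begin{equation}\label{sharp}
 \|P-Q\|\le\sin\frac{\pi\|V\|}{2d}<\frac1{\sqrt2}.
\end{equation}
\item For all $d>0$ and $0\le v<d/2$ there are $A$ and $V$ with
$\|V\|=v$ for which the first inequality in \eqref{sharp} is an
equality.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The projection $Q$ commutes with $A+V$. Hence it maps $\dom A$
into itself, and on $\dom A$ one has
\[
 AQ-QA=QV(I-Q)-(I-Q)VQ .
\]
The right side has norm at most $\|V\|$. By
Corollary~\ref{commutator}, $\sin2\theta\le\sin(\pi\|V\|/d)$, and by
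Corollary~\ref{solution}, $2\theta\le\pi/2$. Therefore
$2\theta\le\pi\|V\|/d$.

(ii) In $L^2(\dR/2\pi\dZ)$ let $Af=-id\,f'$, and let $\sigma=2d\dZ$,
$\Sigma=d+2d\dZ$. Then $S=2P-I$ is the translation by $\pi$. Define a
$2\pi$-periodic function by
\[
 \phi(x)=\frac vd\Bigl(|x|-\frac\pi2\Bigr),\qquad|x|\le\pi,
\]
and let $V$ be the multiplication by $d\cdot\phi'(x)=v\sign(\sin x)$.
Then $\|V\|=v$ and $A+V=e^{-i\phi}Ae^{i\phi}$, so that
$Q=e^{-i\phi}Pe^{i\phi}$. Since $\phi(x+\pi)=-\phi(x)$, one gets
$2Q-I=e^{-2i\phi}S$. Hence
\[
 \|P-Q\|=\tfrac12\max|1-e^{-2i\phi}|=\max|\sin\phi|
 =\sin\frac{\pi v}{2d}. \qedhere
\]
\end{proof}

The example in (ii) also shows that the constant $1/\sqrt2$ in
Theorem~\ref{interval} is best possible. The condition $\|V\|<d/2$
cannot be relaxed: for the diagonal matrices $A=\operatorname{diag}(0,d)$
and $V=\operatorname{diag}(d/2,-d/2)$ one has $Q=0$.

Theorem~\ref{optimal} has consequences for semidefinite perturbations,
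which were studied in \cite{S19}, and for perturbations which are
small only in the relative sense.

\begin{corollary}\label{variants}
Let $A$ satisfy \eqref{gap} and let $P=E_A(\sigma)$.
\begin{enumerate}\def\labelenumi{\rm(\roman{enumi})}
\item If $\alpha I\le V\le\beta I$ and $\beta-\alpha<d$, then
\[
 \|P-E_{A+V}(\sigma+[\alpha,\beta])\|
 \le\sin\frac{\pi(\beta-\alpha)}{4d}.
\]
In particular, this applies to every $V\ge0$ with $\|V\|<d$.
\item Let $A$ be uniformly positive, and let $B$ be a selfadjoint
operator with $\alpha A\le B\le\beta A$ in the sense of forms, where
$0<\alpha\le\beta$. If
$\log(\beta/\alpha)<\rho:=\dist(\log\sigma,\log\Sigma)$, then
\[
 \|P-E_B([\alpha,\beta]\cdot\sigma)\|
 \le\sin\frac{\pi\log(\beta/\alpha)}{4\rho}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Apply Theorem~\ref{optimal} to $V-\frac12(\alpha+\beta)I$.

(ii) One has $(\beta A+s)^{-1}\le(B+s)^{-1}\le(\alpha A+s)^{-1}$ for
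$s>0$. In view of the formula
$\log x=\int_0^\infty((1+s)^{-1}-(x+s)^{-1})\,ds$, the closed forms of
$\log A$ and $\log B$ have the same domain, and $\log B=\log A+V$ with
$(\log\alpha)I\le V\le(\log\beta)I$. Now apply (i) to $\log A$.
\end{proof}

\begin{remark}
If $V$ is off-diagonal with respect to $P$, then the gaps remain open
for $\|V\|<\sqrt3\,d/2$, and in \cite{KMM07} the analog of
\eqref{problem} was raised for this larger range. The perturbation in
Theorem~\ref{optimal}\,(ii) is off-diagonal, so that \eqref{sharp} is
optimal in this class as long as $\|V\|<d/2$. The question for the
larger range is not settled here.
\end{remark}

\section{Nonselfadjoint perturbations and Kre\u{\i}n spaces}
\label{sec5}

Let $A$ satisfy \eqref{gap} and let $P=E_A(\sigma)$. With respect to
$\sH_0=\ran P$ and $\sH_1=\ker P$ write $A=A_0\oplus A_1$ and
$V=(V_{ij})_{i,j=0}^1$, where $V\in[\sH]$ is now arbitrary. An operator
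$X\in[\sH_0,\sH_1]$ is a solution of the Riccati equation
\begin{equation}\label{Riccati}
 A_1X-XA_0=-V_{10}-V_{11}X+XV_{00}+XV_{01}X
\end{equation}
if $X(\dom A_0)\subset\dom A_1$ and \eqref{Riccati} holds on $\dom
A_0$. This equation expresses the invariance of the graph of $X$ under
$A+V$. Recall that if $Q$ is an orthogonal projection with
$\|P-Q\|=\sin\theta<1$, then $\ran Q$ is the graph of an operator in
$[\sH_0,\sH_1]$ of norm $\tan\theta$; see e.g. \cite{DK}.

\begin{theorem}\label{nonsa}
If $\|V\|<d/2$, then \eqref{Riccati} has a solution $X$ with
\[
 \|X\|\le\tan\frac{\pi\|V\|}{2d}<1 .
\]
\end{theorem}

\begin{proof}
Let $V\ne0$ and let $z$ run through the disk $|z|<r:=d/(2\|V\|)$;
note that $r>1$.

First assume that $A$ is bounded. The spectrum of $A+zV$ lies within
distance $\|zV\|<d/2$ of $\spec A$. Let $F_z$ be the Riesz projection
for the part near $\sigma$, and let $Q_z$ be the orthogonal projection
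onto $\ran F_z$. Then $F_z$ is holomorphic,
$Q_z=F_z(F_z+F_z^*-I)^{-1}$ is norm continuous, and $Q_0=P$. Since
$(I-Q_z)(A+zV)Q_z=0$ and $A=A^*$, one has
\[
 \|AQ_z-Q_zA\|=\|(I-Q_z)AQ_z\|\le\|zV\|.
\]
By Corollary~\ref{commutator} the continuous function
$\theta(z)=\arcsin\|P-Q_z\|$ satisfies
$\sin2\theta(z)\le\sin(\pi\|zV\|/d)<1$. Thus it omits the value
$\pi/4$. Since $\theta(0)=0$, it follows that
$\theta(z)\le\pi\|zV\|/(2d)$. So $\ran F_z$ is the graph of a solution
$X(z)$ of \eqref{Riccati}, with $zV$ in place of $V$, and
\begin{equation}\label{Xz}
 \|X(z)\|\le\tan\bigl(\pi\|zV\|/(2d)\bigr)<1 .
\end{equation}
This proves the theorem for bounded $A$.

The function $X(z)$ is holomorphic. Indeed, near a point $z_0$ one has
$X(z)=(I-P)G_z(PG_z)^{-1}$, where $G_zf=F_z(f\oplus X(z_0)f)$,
$f\in\sH_0$. Write $X(z)=\sum_{k\ge1}z^kX_k$. Then $\|X_k\|\le r^{-k}$
by \eqref{Xz}, and $A_1X_k-X_kA_0=Y_k$, where $Y_1=-V_{10}$ and
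\[
 Y_k=X_{k-1}V_{00}-V_{11}X_{k-1}+\sum_{j=1}^{k-2}X_jV_{01}X_{k-1-j},
 \qquad k\ge2.
\]
Fix $\gamma\in L^1(\dR)$ with $\int\gamma(s)e^{ist}ds=1/t$ for $|t|\ge
d$. According to \cite{BDM}, the unique solution of the equation for
$X_k$ is
\begin{equation}\label{Sylv}
 X_k=\int_\dR\gamma(s)\,e^{isA_1}Y_ke^{-isA_0}\,ds .
\end{equation}

Now let $A$ be unbounded. Fix $a_0\in\sigma$ and $a_1\in\Sigma$. Put
$p_n(a)=a$ for $|a|\le n$, and for $|a|>n$ let $p_n(a)$ be $a_0$ or
$a_1$ according as $a\in\sigma$ or $a\in\Sigma$. The bounded operators
$A^{(n)}=p_n(A)$ are reduced by $\sH_0$ and $\sH_1$, and the spectra of
their two parts lie in $\sigma$ and $\Sigma$. Hence the preceding
arguments apply to $A^{(n)}$ with the same $d$ and $\gamma$. Moreover,
$A^{(n)}f\to Af$ for $f\in\dom A$, and $e^{isA^{(n)}}\to e^{isA}$
strongly. By \eqref{Sylv} and induction on $k$, each coefficient
$X_k^{(n)}$ converges strongly as $n\to\infty$. Since
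$\|X_k^{(n)}\|\le r^{-k}$, the operators $X^{(n)}(1)$ have a strong
limit $X$, and it obeys the asserted norm bound. Denote the right side
of \eqref{Riccati} by $Y$. Passing to the limit in the equations for
$X^{(n)}(1)$ gives
\[
 (Xf,A_1g)-(XA_0f,g)=(Yf,g),\qquad f\in\dom A_0,\quad g\in\dom A_1 .
\]
Since $A_1$ is selfadjoint, $Xf\in\dom A_1$ and \eqref{Riccati} holds.
\end{proof}

The symmetry $J=2P-I$ turns $\sH$ into a Kre\u{\i}n space, in which
$A+V$ is selfadjoint precisely when $V^*=JVJ$. For off-diagonal
perturbations of this kind and general sets $\sigma$, $\Sigma$, the
similarity to a Hilbert space selfadjoint operator was proved in
\cite{AMS,AMT} under the condition $\|V\|<d/\pi$.
Theorem~\ref{nonsa} gives the exact threshold.

\begin{corollary}\label{Krein}
Let $V^*=JVJ$ and $\|V\|<d/2$. Then $A+V$ is similar to a selfadjoint
operator in the Hilbert space $\sH$. The statement fails for
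$\|V\|=d/2$.
\end{corollary}

\begin{proof}
Here $V_{00}$ and $V_{11}$ are selfadjoint and $V_{10}=-V_{01}^*$. Let
$X$ be as in Theorem~\ref{nonsa}. Taking adjoints shows that $X^*$
solves \eqref{Riccati} with the indices $0$ and $1$ interchanged.
Therefore $(A+V)W=WC$ on $\dom A$, where
\[
 W=\begin{pmatrix}I&X^*\\X&I\end{pmatrix},\qquad
 C=\begin{pmatrix}A_0+V_{00}+V_{01}X&0\\
                  0&A_1+V_{11}+V_{10}X^*\end{pmatrix}.
\]
The operator $I-W$ has norm less than one, maps $\dom A$ into itself,
and has a bounded commutator with $A$. Hence the Neumann series for
$W^{-1}$ converges on $\dom A$ in the graph norm. Thus $W(\dom A)=\dom
A$, and $A+V$ is similar to $C$.

Next, $WJW=JG$ with the uniformly positive operator
$G=(I-X^*X)\oplus(I-XX^*)$. Since $J(A+V)$ is selfadjoint, so is
$WJ(A+V)W=JGC$. This operator is block diagonal, and hence $GC$ is
selfadjoint as well. Consequently,
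$G^{1/2}CG^{-1/2}=G^{-1/2}(GC)G^{-1/2}$ is selfadjoint.

Finally, for
\[
 A=\frac d2\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 V=\frac d2\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
the matrix $A+V$ is nonzero and nilpotent.
\end{proof}

\end{document}
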